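\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Two determinantal formulae for the temperature and the conductivity inside a rod from data at one end}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\partial_x(a(x,t)\partial_xu)$ in a rod of which only one end is accessible. The length of the rod is unknown. So is the conductivity $a$, which depends on position and time and is only assumed to be measurable and bounded between two positive constants. We prove that the Neumann-to-Dirichlet map at the accessible end determines both. Two explicit formulae are given, one for the temperature inside the unknown rod and one for $a$, together with a logarithmic stability estimate. An equation with bounded lower order terms is determined up to its natural gauge. The proofs use a special fundamental solution that is built from the data, and the total positivity of the heat kernel.

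\noindent AMS: 35R30, 35K10, 15B48
\end{abstract}

\section{Introduction}

Suppose that we can heat one end of a rod and read the temperature there. The rest of the rod is hidden. Its material may be finely layered and may change with time, and we do not know how. Can one find the temperature inside? Can one find the material?

For a {\it known} homogeneous body Ikehata \cite{I} answered the first question by two analytical formulae, which use lateral Cauchy data and a part of the initial temperature. Here we answer both questions in one space dimension for an unknown body, without any smoothness of its conductivity.

Let $0<L<\infty$ and $0<T<\infty$. Let $a$ be a measurable function on $]0,L[\times]0,T[$, bounded between two positive constants. Let $u$ satisfy
\begin{equation}\label{heat}
\begin{gathered}
\partial_tu=\partial_x(a(x,t)\partial_xu)\quad\text{in }]0,L[\times]0,T[,\\
-a\partial_xu|_{x=0}=f,\qquad a\partial_xu|_{x=L}=g .
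\end{gathered}
\end{equation}
When $g=0$ and $u(\cdot,0)=0$, the temperature at the accessible end has the form
\[
u(0,t)=(Rf)(t)=\int_0^tk(t,s)f(s)\,ds .
\]
The operator $R$ is the Neumann-to-Dirichlet map. Its kernel $k$ is continuous for $s<t$. The problem is to compute $L$ and $a$ from $k$, and to compute an arbitrary solution of \eqref{heat} from $k$ and its Cauchy data at $x=0$. Note that both $a$ and $k$ are functions of two variables, so the data have no spare variable.

We shall prove that {\it $k$ determines $L$, and determines $a$ almost everywhere}. The formulae, stated precisely in Sections 4 and 5, are as follows. For a small $\delta>0$ set
\[
M_N(t)=\big(k(t+i\delta,\,t-j\delta)\big)_{i,j=1}^N,\qquad
\ell_N(t)=\one^TM_N(t)^{-1}\one ,
\]
where $\one=(1,\dots,1)^T$. Given $0<x<L$, let $N=N(x,t)$ be the least integer with $\ell_N(t)\ge x$. If $f$ vanishes near the time $t$, then
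\begin{equation}\label{first}
\int_0^xu(y,t)\,dy=\lim_{\delta\to0}\ \one^TM_N(t)^{-1}\big(u(0,t+i\delta)\big)_{i=1}^N .
\end{equation}
The initial temperature and the bounded flux $g$ are arbitrary and need not be known. Two applications of \eqref{first} give the amount $H(x,t;y,s)$ of heat in $[0,x]$ at time $t$ when the temperature at time $s$ is the indicator function of $[0,y]$. The second formula is
\begin{equation}\label{second}
a(x,t)=\lim_{\tau\to0+}\frac{\pi}{\tau}\big(x-H(x,t+\tau;x,t)\big)^2\quad\text{a.e.}
\end{equation}

We now describe the method and the plan of the paper.

\subsection{The approach}

As in \cite{I}, the solution is tested against a special fundamental solution with a large parameter. Since $a$ is unknown, no exponential solutions are at hand. Instead we apply $N$ heat pulses at the accessible end just before the time $t$. Their sizes are chosen so that the temperature at that end vanishes at $N$ instants just after $t$. This requires only the matrix $M_N(t)$. We call the resulting fundamental solution $S_N$.

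First we show in Section 2 that the heat kernel is totally nonnegative along the boundary of a space-time rectangle.

Second we deduce in Section 3 that the pulses act like an absorbing wall. There is a depth $x_N$ such that, up to a small error, they remove all the heat from $[0,x_N]$ and leave the heat beyond $x_N$ untouched. As $N$ grows, $x_N$ moves in small steps through the whole rod, while the duration $2N\delta$ remains small.

Finally, the amount of heat removed is the sum of the pulses, which is known. For the solution $u=1$ it measures the depth of the wall. For a general solution it gives \eqref{first}. See Section 4. The conductivity and the stability estimate are treated in Section 5, and lower order terms in Section 6.

There is a probabilistic picture behind this, which the proofs do not use. The kernel $S_N$ describes a diffusing particle that must avoid $N$ nested, non-intersecting excursions from the end $x=0$. These push one another into the rod, and the outermost one is the wall.

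\subsection{Earlier work}

With a known conductivity the first question is the sideways heat problem; see Carasso \cite{C} and \cite{I}. If $a$ is unknown but independent of time, a Laplace transform leads to Krein's inverse spectral problem for a string \cite{KK}, which needs no smoothness. This reduction is lost when $a$ depends on time.

For time-dependent conductivities, Elayyan and Isakov \cite{EI} treated moving inclusions. In one dimension Daido, Kang and Nakamura \cite{DKN} and Gaitan, Isozaki, Poisson, Siltanen and Tamminen \cite{G} recovered moving interfaces. In higher dimensions Feizmohammadi \cite{F} treated smooth isotropic coefficients, using the whole boundary and geometric hypotheses. Feizmohammadi, Kian and Uhlmann \cite{FKU} solved the linearized problem for a time-dependent potential with data on a part of the boundary. We know of no published uniqueness theorem for a general $a(x,t)$ in \eqref{heat}, even a smooth one.

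Our theorem is a parabolic counterpart of the theorem of Astala and P\"aiv\"arinta \cite{AP} on bounded measurable conductivities in the plane. The recently announced solution of the anisotropic Calder\'on problem from a boundary patch \cite{O} concerns smooth elliptic equations in dimension at least three. We use neither result.

\subsection{Origin of the tools}

Total positivity of one-dimensional diffusions goes back to Sturm, to Gantmacher and Krein \cite{GK}, and to Karlin and McGregor \cite{KM}. See Fomin \cite{Fo} for kernels between boundary arcs. Lemma 3.2 below is a form of a determinantal inequality in \cite{GK}. Minors of boundary measurements are the basic tool for recovering finite planar networks \cite{CIM,P}.

Measuring the size of a region by inverting the data on the constant solution is the idea of Sondhi and Gopinath \cite{SG} and of the boundary control method \cite{B} for wave equations. There the region is cut out by the finite speed of propagation. If $a$ is independent of time, $M_N$ is a Hankel matrix, and $\ell_N$ is related to Stieltjes strings and to the optimal grids of \cite{BDK}. What is added here is that total positivity cuts out such a region for a parabolic equation, with no spectral theory and no regularity of the coefficients.

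\section{The direct problem and total positivity}

Until Section 4.2 we allow lower order terms. Fix $\Lambda\ge1$ and assume that $a,b_1,b_2,q$ are real and measurable, with
\begin{equation}\label{bounds}
\Lambda^{-1}\le a\le\Lambda,\qquad \Lambda^{-1}\le L\le\Lambda,\qquad |b_1|,\,|b_2|,\,|q|\le\Lambda .
\end{equation}
The letters $C$ and $c$ denote positive constants that depend only on $\Lambda$ and $T$. For $u,\varphi\in H^1(0,L)$ set
\[
A(t;u,\varphi)=\int_0^L(au_x\varphi_x+b_1u\varphi_x+b_2u_x\varphi+qu\varphi)\,dx .
\]
Then
\begin{equation}\label{coer}
A(t;\varphi,\varphi)\ge c\|\varphi_x\|_2^2-C\|\varphi\|_2^2 .
\end{equation}
A {\it solution with fluxes} $f,g\in L^\infty(J)$ on a time interval $J$ is a function $u\in L^2(J;H^1)$ with $u'\in L^2(J;(H^1)')$ such that
\begin{equation}\label{weak}
\langle u',\varphi\rangle+A(t;u,\varphi)=f(t)\varphi(0)+g(t)\varphi(L),\qquad\varphi\in H^1(0,L).
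\end{equation}
It exists and is unique for each initial value in $L^2$; see \cite{DL}. We call it {\it free} if $f=g=0$. An {\it adjoint solution} $v$ belongs to the same class and satisfies $-\langle v',\varphi\rangle+A(t;\varphi,v)=0$. Problem \eqref{heat} is the case $b_1=b_2=q=0$.

\subsection{The fundamental solution}

We need the following facts from the theory of Nash and Aronson \cite{N,A}. They are proved there on the whole space. They carry over to the rod by the method of images, after $a,q$ are extended evenly and $b_1,b_2$ oddly, with period $2L$.

There is a continuous kernel $\Gamma(x,t;y,s)$, $0\le s<t\le T$, which is a free solution in $(x,t)$ and an adjoint solution in $(y,s)$. It satisfies
\begin{equation}\label{gauss}
\frac{c}{\sqrt{t-s}}\,e^{-C|x-y|^2/(t-s)}\le\Gamma(x,t;y,s)\le\frac{C}{\sqrt{t-s}}\,e^{-c|x-y|^2/(t-s)} .
\end{equation}
For $X=(x,t)$ and $Y=(y,s)$ with $s<t$, solutions and adjoint solutions are given by
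\begin{align}
u(X)&=\int_0^L\Gamma(X;z,s)u(z,s)\,dz+\int_s^t\big(\Gamma(X;0,\theta)f(\theta)+\Gamma(X;L,\theta)g(\theta)\big)d\theta,\label{repu}\\
v(Y)&=\int_0^Lv(z,t)\Gamma(z,t;Y)\,dz.\label{repv}
\end{align}
In particular $k(t,s)=\Gamma(0,t;0,s)$. There is $\alpha=\alpha(\Lambda,T)\in]0,1/2]$ such that a bounded free solution on $[s,s']$ satisfies
\begin{equation}\label{holder}
|u(x,t)-u(x',t')|\le C\Big(\frac{|x-x'|^2+|t-t'|}{\tau}\Big)^{\alpha}\|u\|_\infty,\qquad t,t'\in[s+\tau,s'] .
\end{equation}
The same holds for adjoint solutions, with time reversed.

We put $\Gamma=0$ for $t\le s$. By \eqref{gauss}, $\Gamma(X;Y)$ is then continuous for $X\ne Y$. If the coefficients converge a.e.\ under the bounds \eqref{bounds}, the solutions converge by the energy estimate. Hence, by \eqref{holder}, so does $\Gamma(X;Y)$.

\subsection{Total positivity along the boundary}

Let $0\le t_-<t_0<t_+\le T$. The points $(0,t_0)$ and $(L,t_+)$ cut the boundary of the rectangle $[0,L]\times[t_-,t_+]$ into two open arcs. The {\it upper arc} goes up the left side and then along the top. The {\it lower arc} goes down the left side, along the bottom and up the right side. We order each arc from $(0,t_0)$ to $(L,t_+)$ and denote the order by $\prec$.

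\begin{proposition}\label{TN}
If $X_1\prec\dots\prec X_n$ lie on the upper arc and $Y_1\prec\dots\prec Y_n$ on the lower arc, then $\det(\Gamma(X_i;Y_j))\ge0$.
\end{proposition}

\begin{proof}
By approximation we may assume that the coefficients are smooth and that no $Y_j$ is a corner. Choose smooth probability densities supported in small disjoint subarcs around the $Y_j$. Let $w_j$ be the solution whose only nonzero datum, an initial value or a flux, is the $j$-th density. It is smooth on the closed rectangle. By \eqref{repu} it suffices to show that $B=(w_j(X_i))$ has a nonnegative determinant.

We use induction on $n$, and may assume that $B$ is invertible. Choose $\xi$ so that $w=\sum\xi_jw_j$ satisfies $w(X_i)=(-1)^{i-1}$. Let $O_i$ be the component of $\{(-1)^{i-1}w>0\}$ in the closed rectangle that contains $X_i$.

We claim that $O_i$ meets the support of a density whose index $j(i)$ satisfies $(-1)^{i-1}\xi_{j(i)}>0$. Otherwise the Lipschitz function $z=w1_{O_i}$ vanishes at $t=t_-$, and testing \eqref{weak} with $z$ gives
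\[
\frac12\frac d{dt}\|z\|_2^2+A(t;z,z)\le0 .
\]
Then $z=0$ by \eqref{coer}, which is false at $X_i$.

The signs show that $j(i)\ne j(i+1)$. The sets $O_i$ and $O_{i+1}$ are disjoint and path connected, and two paths in a rectangle that join interlaced pairs of boundary points must meet. Hence $j(i)<j(i+1)$. It follows that $j(i)=i$, and in particular $\xi_1>0$.

By Cramer's rule, $\xi_1\det B=\sum_i\det B_{i1}$, where $B_{i1}$ is $B$ without row $i$ and column $1$. The sum is nonnegative by induction, and it equals $1$ if $n=1$. Thus $\det B\ge0$.
\end{proof}

\begin{proposition}\label{rank}
For $s<t$ the kernel $\Gamma(\cdot,t;\cdot,s)$ has infinite rank.
\end{proposition}

\begin{proof}
Fix $0<z_1<\dots<z_n<L$ and divide $[s,t]$ into equal steps of a small length $\tau$. Let $y_i,y_i'$ lie within $\sqrt\tau$ of $z_i$. By \eqref{gauss}, the one-step matrix $(\Gamma(y_i',\theta+\tau;y_j,\theta))$ has a positive, strictly dominant diagonal. So its determinant is positive.

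By \eqref{repu} and the Cauchy--Binet formula, $\det(\Gamma(z_i,t;z_j,s))$ is the integral of the product of the one-step determinants over ordered intermediate configurations. The integrand is nonnegative by Proposition \ref{TN} and positive on an open set. Thus the rank is at least $n$.
\end{proof}

\section{A fundamental solution with an absorbing wall}

From now on $\delta>0$ is smaller than a constant that depends only on $\Lambda$ and $T$. Set
\[
N_*=\lfloor\delta^{-3/4}\rfloor,\qquad h=2\delta^{1/4},\qquad\eta=\delta^{1/5},\qquad r=\delta^{1/10}.
\]
Then $(N_*+1)\delta<h<\eta/2$. Fix $t_0\in[\eta,T-\eta]$ and put $t_\pm=t_0\pm h$ and
\[
P_i=(0,t_0+i\delta),\qquad Q_j=(0,t_0-j\delta),\qquad M_N=M_N(t_0)=(\Gamma(P_i;Q_j))_{i,j=1}^N .
\]
We always take $0\le N\le N_*$.

\begin{definition}
If $M_N$ is invertible, define
\[
K_N(X;Y)=\sum_{i,j=1}^N\Gamma(X;Q_j)(M_N^{-1})_{ji}\Gamma(P_i;Y),\qquad S_N=\Gamma-K_N .
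\]
Here $K_0=0$ and $\det M_0=1$. For $X=(x,t_+)$ and $Y=(y,t_-)$ we write simply $\Gamma(x,y)$, $K_N(x,y)$ and $S_N(x,y)$. We set
\[
m_N=\int_0^L\!\!\int_0^LS_N(x,y)\,dx\,dy .
\]
\end{definition}

\subsection{Positivity}

The kernel $S_N$ is a Schur complement. Therefore $\det M_N\cdot\det(S_N(X_i;Y_j))$ is the minor of $\Gamma$ with rows $P_1,\dots,P_N,X_1,\dots,X_n$ and columns $Q_1,\dots,Q_N,Y_1,\dots,Y_n$. If $\det M_N>0$, Proposition \ref{TN} gives
\begin{equation}\label{STN}
\det(S_N(X_i;Y_j))\ge0\quad\text{if}\quad P_N\prec X_1\prec\dots\prec X_n,\quad Q_N\prec Y_1\prec\dots\prec Y_n .
\end{equation}
This holds on the arcs of any rectangle $[0,L]\times[t_0-\tau,t_0+\tau]$ with $N\delta<\tau\le h$.

\begin{lemma}\label{pos}
All $\det M_N$ are positive, and
\begin{equation}\label{pivot}
\det M_{N+1}\ge e^{-C/\delta}\,m_N\det M_N .
\end{equation}
If $P_N\prec X$ and $Q_N\prec Y$, then
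\begin{equation}\label{mono}
0\le K_1(X;Y)\le\dots\le K_N(X;Y)\le\Gamma(X;Y).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\det M_N>0$. Put $\tau=(N+\frac12)\delta$ and $\tilde S(x,y)=S_N(x,t_0+\tau;y,t_0-\tau)$. This function is continuous, and nonnegative by \eqref{STN}. It is not identically zero, by Proposition \ref{rank}, because $K_N$ has finite rank. If $X$ is later than $t_0+\tau$ and $Y$ is earlier than $t_0-\tau$, then \eqref{repu} and \eqref{repv} give
\begin{equation}\label{CK}
S_N(X;Y)=\iint\Gamma(X;x,t_0+\tau)\,\tilde S(x,y)\,\Gamma(y,t_0-\tau;Y)\,dx\,dy>0 .
\end{equation}
By the upper bound in \eqref{gauss}, this implies $m_N\le C\iint\tilde S$. By the lower bound, it implies
\[
\frac{\det M_{N+1}}{\det M_N}=S_N(P_{N+1};Q_{N+1})\ge e^{-C/\delta}\iint\tilde S>0 .
\]
The first two assertions follow by induction. One step of Gaussian elimination reads
\begin{equation}\label{elim}
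S_{j-1}(X;Y)-S_j(X;Y)=\frac{S_{j-1}(X;Q_j)\,S_{j-1}(P_j;Y)}{S_{j-1}(P_j;Q_j)} .
\end{equation}
For $j\le N$ the right side is nonnegative by \eqref{STN}, and so is $S_N(X;Y)$. This proves \eqref{mono}.
\end{proof}

The next lemma is the key point. It will show that if heat starting at one point is absorbed, then heat starting nearer to the accessible end cannot survive.

\begin{lemma}\label{cross}
For $y<y'$ and all $x,x'$ we have
\begin{equation}\label{crossing}
S_N(x,y)\,K_N(x',y')\le S_N(x,y')\,K_N(x',y).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume $x,x'<L$. For $1\le j\le N$ put $\psi_j(y)=S_{j-1}(P_j;y,t_-)$, which is positive by \eqref{CK}. By \eqref{elim},
\begin{equation}\label{rankone}
K_N(x',y)=\sum_{j=1}^N\varphi_j(x')\psi_j(y),\qquad
\varphi_j(x')=\frac{S_{j-1}(x',t_+;Q_j)}{S_{j-1}(P_j;Q_j)}\ge0 .
\end{equation}
Put also $\psi_{N+1}(y)=S_N(x,y)\ge0$. Let $X=P_{j+1}$ if $j<N$, and $X=(x,t_+)$ if $j=N$. Then \eqref{elim} gives
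\[
\frac{\psi_{j+1}(y)}{\psi_j(y)}=\frac{S_{j-1}(X;y,t_-)}{S_{j-1}(P_j;y,t_-)}-\frac{S_{j-1}(X;Q_j)}{S_{j-1}(P_j;Q_j)} .
\]
This is nondecreasing in $y$, by \eqref{STN} for the $2\times2$ minors of $S_{j-1}$. Hence $\psi_{N+1}/\psi_j$ is a product of nonnegative nondecreasing functions, and
\[
\psi_{N+1}(y)\psi_j(y')\le\psi_{N+1}(y')\psi_j(y).
\]
Multiply by $\varphi_j(x')$ and sum over $j$.
\end{proof}

\subsection{Absorption in the whole rod}

\begin{lemma}\label{full}
We have $m_{N_*}<\delta$. If $1\le N\le N_*$ and $m_{N-1}\ge\delta$, then
\begin{equation}\label{lower}
\det M_N\ge\exp(-C\delta^{-7/4}).
\end{equation}
\end{lemma}

\begin{proof}
The sequence $m_N$ is nonincreasing by \eqref{mono}. So \eqref{lower} follows from \eqref{pivot}. It remains to show that \eqref{lower} fails for $N=N_*$.

Put $z_i=\Gamma(P_i;\cdot,t_0)$ and $w_j(t)=\Gamma(\cdot,t;Q_j)$. The entries of $M_N$ are the scalar products $(z_i,w_j(t_0))$ in $L^2(0,L)$. Let $n=\lfloor N/2\rfloor$ and $s=t_0-(N-n)\delta$. For $s\le t\le t_0$ let $D(t)$ be the Gram determinant of the $n$ functions $w_j(t)$ with $j>N-n$. By \eqref{gauss}, $\Gamma$ has $L^2$ norm at most $C\delta^{-1/4}$ when its two times differ by at least $\delta$. The Cauchy--Schwarz and Hadamard inequalities for exterior products therefore give
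\[
\det M_N\le(C\delta^{-1/4})^{2N-n}D(t_0)^{1/2},\qquad D(s)^{1/2}\le(C\delta^{-1/4})^n .
\]

We estimate $D$ by the usual trace formula for volumes; compare \cite[Chapter V]{T}. The function $D$ is absolutely continuous, since
\[
\frac d{dt}(w_i,w_j)=-A(t;w_i,w_j)-A(t;w_j,w_i).
\]
Where $D>0$, Jacobi's formula gives $D'=-2D\sum_lA(t;e_l,e_l)$ a.e., with $e_1,\dots,e_n$ an orthonormal basis of the span of these $w_j(t)$. The sum $\sum_l\|\partial_xe_l\|_2^2$ is at least the sum $\sum_{l=0}^{n-1}(\pi l/L)^2$ of the first $n$ Neumann eigenvalues. So \eqref{coer} yields $D'\le(Cn-cn^3)D$. Since $t_0-s\ge N\delta/2$, we obtain for $N=N_*$ and small $\delta$
\[
\det M_N\le\exp\big(CN\log(1/\delta)-cN^4\delta\big)\le\exp(-c\delta^{-2}).
\]
This is incompatible with \eqref{lower}.
\end{proof}

\subsection{The depth of the wall}

\begin{proposition}\label{wall}
There are points $0=x_0\le x_1\le\dots\le x_{N_*}\le L$ such that
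\begin{equation}\label{steps}
x_N-x_{N-1}\le4r,\qquad L-x_{N_*}\le C\delta,
\end{equation}
and
\begin{equation}\label{Kwall}
\int_0^L\!\!\int_0^L\big|K_N(x,y)-\Gamma(x,y)1_{\{y<x_N\}}\big|\,dx\,dy\le Cr .
\end{equation}
\end{proposition}

\begin{proof}
Since $r^2/h=\delta^{-1/20}/2$, it follows from \eqref{gauss} that, for all $y$,
\begin{equation}\label{tail}
c_0\le\int_0^L\Gamma(x,y)\,dx\le C,\qquad\int_{|x-y|\ge r}\Gamma(x,y)\,dx\le\delta^3 ,
\end{equation}
where $c_0=c_0(\Lambda,T)>0$. Put
\[
\kappa_N(y)=\int_0^LK_N(x,y)\,dx,\qquad\sigma_N(y)=\int_0^LS_N(x,y)\,dx .
\]
Recall that $K_N$ and $S_N$ are nonnegative and have the sum $\Gamma$.

Let $y+2r\le y'$. Integrate \eqref{crossing} over $|x-y|<r$ and over all $x'$. For such $x$ we have $|x-y'|\ge r$. Thus \eqref{tail} gives $(\sigma_N(y)-\delta^3)\kappa_N(y')\le C\delta^3$, and hence
\[
\sigma_N(y)\,\kappa_N(y')\le\delta^2 .
\]
Define $x_N=\sup\{y:\kappa_N(y)>\delta\}$, with $x_N=0$ if the set is empty. These points are nondecreasing in $N$ by \eqref{mono}, and
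\begin{equation}\label{dich}
\kappa_N(y)\le\delta\quad\text{for }y>x_N,\qquad\sigma_N(y)\le\delta\quad\text{for }y<x_N-2r .
\end{equation}
The left side of \eqref{Kwall} equals $\int_0^{x_N}\sigma_N\,dy+\int_{x_N}^L\kappa_N\,dy$. So \eqref{Kwall} follows. Moreover $(c_0-\delta)(L-x_{N_*})\le m_{N_*}<\delta$ by Lemma \ref{full}.

It remains to bound the steps. Let $x_{N-1}<y<x_N-2r$. By \eqref{rankone}, \eqref{tail} and \eqref{dich},
\[
\psi_N(y)\int_0^L\varphi_N\,dx=\kappa_N(y)-\kappa_{N-1}(y)\ge c_0-2\delta,\qquad
\psi_N(y)\int_{|x-y|\ge r}\varphi_N\,dx\le\delta^3 .
\]
Thus more than half of the mass of $\varphi_N$ lies within distance $r$ of $y$. Two such points $y$ are less than $2r$ apart. Hence $x_N-x_{N-1}\le4r$.
\end{proof}

\section{A computation formula for the temperature}

\subsection{The basic estimate}

Let $u$ be a solution with fluxes $f,g$, and let $v$ be an adjoint solution. Define $\mathbf u,\mathbf v\in\mathbb R^N$ by
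\begin{equation}\label{vectors}
\mathbf u_i=u(P_i)-\int_{t_0-N\delta}^{t_0+i\delta}k(t_0+i\delta,\theta)f(\theta)\,d\theta,\qquad\mathbf v_j=v(Q_j).
\end{equation}
These vectors involve only $k$ and data at $x=0$. Put $\gamma=\alpha/20$, with $\alpha$ as in \eqref{holder}.

\begin{theorem}\label{basic}
Let $u$ and $v$ be defined and bounded for $|t-t_0|\le\eta$. Then, for $N\le N_*$,
\begin{equation}\label{main}
\Big|\mathbf v^TM_N^{-1}\mathbf u-\int_0^{x_N}u(y,t_0)v(y,t_0)\,dy\Big|
\le C\delta^\gamma\big(\|u\|_\infty+\|f\|_\infty+\|g\|_\infty\big)\|v\|_\infty .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that all four norms are at most $1$. Let $\mu$ be the measure on the lower arc that equals $f(\theta)d\theta$ on $\{0\}\times]t_-,t_0-N\delta[$, $u(y,t_-)dy$ on the bottom, and $g(\theta)d\theta$ on the right side. By \eqref{repu} and \eqref{repv},
\[
\mathbf u_i=\int\Gamma(P_i;Y)\,d\mu(Y),\qquad\mathbf v_j=\int_0^Lv(x,t_+)\Gamma(x,t_+;Q_j)\,dx .
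\]
Therefore
\[
\mathbf v^TM_N^{-1}\mathbf u=\iint v(x,t_+)K_N(x,t_+;Y)\,dx\,d\mu(Y).
\]
The measure $\mu$ is carried by points $Y$ with $Q_N\prec Y$. So $0\le K_N\le\Gamma$ in this integral, and the two vertical sides contribute $O(h)$. By \eqref{Kwall} and \eqref{repv}, the bottom contributes
\[
\int_0^{x_N}u(y,t_-)v(y,t_-)\,dy+O(r).
\]

Finally we replace $t_-$ by $t_0$. By \eqref{gauss} and \eqref{repu}, $u$ differs by $O(\sqrt\eta)$ from the free solution with the same value at time $t_0-\eta$. Applying \eqref{holder} to this free solution and to $v$, we see that the replacement costs $O((h/\eta)^\alpha+\sqrt\eta)$. All the errors are $O(\delta^\gamma)$.
\end{proof}

\subsection{The formula}

In this subsection and in Section 5 we return to \eqref{heat}, so that $b_1=b_2=q=0$. The constant $1$ is now both a free solution and an adjoint solution. Hence $\Gamma$ has integral $1$ in $x$ and in $y$, and
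\begin{equation}\label{ell}
\ell_N(t_0)=\one^TM_N^{-1}\one=\iint K_N(x,y)\,dx\,dy=L-m_N .
\end{equation}
By Lemmas \ref{pos} and \ref{full},
\begin{equation}\label{ellL}
0=\ell_0\le\ell_1\le\dots\le\ell_{N_*},\qquad L-\delta<\ell_{N_*}\le L .
\end{equation}
Thus, for $0<x\le L-\delta$, the integer $N(x,t_0)$ of the introduction exists and is at most $N_*$. Theorem \ref{basic} with $u=v=1$, together with \eqref{steps}, gives
\begin{equation}\label{ellx}
|\ell_N-x_N|\le C\delta^\gamma\quad(N\le N_*),\qquad|\ell_{N(x,t_0)}-x|\le C\delta^\gamma .
\end{equation}

\begin{theorem}\label{temp}
Let $0<t_0<T$ and $0<x<L$. Let $u$ be a solution of \eqref{heat} near the time $t_0$, with bounded fluxes. With $N=N(x,t_0)$ and $\mathbf u$ as in \eqref{vectors}, set
\[
I_\delta(x)=\one^TM_N(t_0)^{-1}\mathbf u .
\]
Then, as $\delta\to0$,
\begin{equation}\label{Ifor}
I_\delta(x)=\int_0^xu(y,t_0)\,dy+O(\delta^\gamma)
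\end{equation}
uniformly for $0<x\le L-\delta$, and
\begin{equation}\label{ufor}
u(x,t_0)=\lim_{\delta\to0}|\log\delta|\,\Big\{I_\delta\Big(x+\frac1{|\log\delta|}\Big)-I_\delta(x)\Big\}.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{repu}, $u$ is bounded and continuous near the time $t_0$. Theorem \ref{basic} with $v=1$ and \eqref{ellx} give \eqref{Ifor}. Since $\delta^\gamma\log\delta\to0$, formula \eqref{ufor} follows.
\end{proof}

\begin{remark}
The right side of \eqref{ufor} does not involve $a$, $L$, $\Lambda$, $g$ or the initial temperature. It uses $k$ and the Cauchy data only at times within $\delta^{1/4}$ of $t_0$.
\end{remark}

\section{A computation formula for the conductivity and its stability}

For $0\le x,y\le L$ and $s<t$ set
\[
H(x,t;y,s)=\int_0^x\!\!\int_0^y\Gamma(x',t;y',s)\,dy'\,dx' ,
\]
and let $H=\min(x,y)$ for $t=s$. The function $H$ is $1$-Lipschitz in $x$ and in $y$. By \eqref{gauss}, a solution with values in $[0,1]$ moves at most $C\sqrt\tau$ of heat across a point in time $\tau$. The same is true of adjoint solutions. Hence $H$ is H\"older continuous of order $1/2$ in $t$ and in $s$, with constant $C$.

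\subsection{Computation of $H$ and of $a$}

Let $B=(k(t+i\delta,s-j\delta))_{1\le i\le N,\,1\le j\le N'}$, and define
\[
H_{N,N'}(t,s)=\one^TM_N(t)^{-1}B\,M_{N'}(s)^{-1}\one .
\]

\begin{lemma}\label{double}
If $\eta\le s$, $s+4\eta\le t\le T-\eta$ and $N,N'\le N_*$, then
\[
\big|H_{N,N'}(t,s)-H(\ell_N(t),t;\ell_{N'}(s),s)\big|\le C\delta^\gamma(t-s)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The function $w(X)=\sum_j\Gamma(X;0,s-j\delta)\,(M_{N'}(s)^{-1}\one)_j$ is a free solution on $[t-\eta,t+\eta]$. For $X$ in this time interval, apply Theorem \ref{basic} at the time $s$ with $u=1$ and $v=\Gamma(X;\cdot)$. Together with \eqref{ellx} this gives
\[
w(X)=\int_0^{\ell_{N'}(s)}\Gamma(X;y,s)\,dy+O\big(\delta^\gamma(t-s)^{-1/2}\big).
\]
In particular $|w|\le C(t-s)^{-1/2}$. Now apply Theorem \ref{basic} and \eqref{ellx} at the time $t$, with $u=w$ and $v=1$.
\end{proof}

Extend $a$ by zero to $\mathbb R^2$, and put
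\[
E_\tau(x,t)=\sqrt{\pi/\tau}\,\big(x-H(x,t+\tau;x,t)\big).
\]

\begin{lemma}\label{freeze}
Let $d=\min(x,L-x)>0$ and $0<t<t+\tau\le T$. Then
\begin{equation}\label{Etau}
\begin{split}
\big|E_\tau(x,t)-\sqrt{a(x,t)}\big|^2\le{}&C\int_0^1\!\!\int_{\mathbb R}|a(x+\sqrt\tau\xi,t+\tau\theta)-a(x,t)|^2\,W(\xi,\theta)\,d\xi\,d\theta\\
&+Ce^{-cd^2/\tau},
\end{split}
\end{equation}
where $W(\xi,\theta)=(1-\theta)^{-1}e^{-c\xi^2/(1-\theta)}$ is integrable.
\end{lemma}

\begin{proof}
Put $a_0=a(x,t)$ and $F=x-H(x,t+\tau;x,t)$. Let $w(z,t')$ be the free solution that equals $1_{[0,x]}$ at time $t$. We have $0\le w\le1$ and $\int w\,dz=x$. The energy identity gives
\[
2\int_t^{t+\tau}\!\!\int_0^Law_z^2\,dz\,dt'=\int_0^Lw(1-w)\,dz\Big|_{t'=t+\tau}\le2F\le C\sqrt\tau .
\]
Let $v$ be the bounded solution of $v_{t'}+a_0v_{zz}=0$ on the line that equals $1_{\{z>x\}}$ at time $t+\tau$. Then
\[
\frac d{dt'}\int_0^Lwv\,dz=-\int_0^L(a-a_0)w_zv_z\,dz-\big[a_0wv_z\big]_{z=0}^{z=L}.
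\]
The integral $\int_0^Lwv\,dz$ equals $F$ at time $t+\tau$. At time $t$ it equals
\[
\int_0^x\tfrac12\operatorname{erfc}\Big(\frac{x-z}{2\sqrt{a_0\tau}}\Big)dz=\sqrt{a_0\tau/\pi}+O\big(\sqrt\tau e^{-cd^2/\tau}\big).
\]
Since $v_z$ is a Gaussian, the boundary terms contribute $O(\sqrt\tau e^{-cd^2/\tau})$, and
\[
v_z(x+\sqrt\tau\xi,t+\tau\theta)^2\le C\tau^{-1}W(\xi,\theta).
\]
Integrating in $t'$ and applying the Cauchy--Schwarz inequality, we obtain \eqref{Etau}.
\end{proof}

\begin{theorem}\label{unique}
Let $a$ be measurable and bounded between two positive constants. Then the map $R$ determines $L$, and determines $a$ almost everywhere in $]0,L[\times]0,T[$. More precisely, for $0<s<t<T$ and $0<x,y<L$,
\[
L=\lim_{\delta\to0}\ell_{N_*}(t),\qquad H(x,t;y,s)=\lim_{\delta\to0}H_{N(x,t),\,N(y,s)}(t,s),
\]
and $a$ is given by \eqref{second} at almost every point.
\end{theorem}

\begin{proof}
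The first formula follows from \eqref{ellL}, and the second from Lemma \ref{double} and \eqref{ellx}. Almost every $(x,t)$ is a Lebesgue point of $a$ with respect to parabolic cylinders. At such a point $a(x+\sqrt\tau\xi,t+\tau\theta)\to a(x,t)$ locally in measure as $\tau\to0$. Since $a$ is bounded and $W$ is integrable, the right side of \eqref{Etau} tends to $0$. This proves \eqref{second}.
\end{proof}

\subsection{Stability}

The function $H$ encodes the whole heat flow in the rod. We show that it depends logarithmically on the data, with no assumption beyond \eqref{bounds}.

\begin{theorem}\label{stab}
Let two rods $(L_1,a_1)$ and $(L_2,a_2)$ satisfy \eqref{bounds}. Suppose that the norm of $R_1-R_2$ on $L^2(0,T)$ is at most $\varepsilon\in]0,1/2[$. Put $L=\min(L_1,L_2)$. Then
\begin{equation}\label{stabH}
|L_1-L_2|+\sup|H_1-H_2|\le C|\log\varepsilon|^{-\gamma/4},
\end{equation}
the supremum being taken over $0\le x,y\le L$ and $0\le s\le t\le T$.

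Suppose in addition that $\|a_i(\cdot+\zeta)-a_i\|_{L^2(\mathbb R^2)}\le\Lambda|\zeta|^\beta$ for $i=1,2$, all $\zeta\in\mathbb R^2$ and some $0<\beta\le1/2$. Then
\begin{equation}\label{staba}
\|a_1-a_2\|_{L^2(]0,L[\times]0,T[)}\le C|\log\varepsilon|^{-\beta\gamma/8}.
\end{equation}
\end{theorem}

H\"older continuous conductivities and conductivities of bounded variation satisfy the additional condition for some $\beta$ and $\Lambda$.

\begin{proof}
We may assume that $\varepsilon$ is small. Define $\delta$ by $\varepsilon=\exp(-\delta^{-2})$. The mean of $k_1-k_2$ over a square of side $\sqrt\varepsilon$ is at most $\sqrt\varepsilon$ in modulus. Hence \eqref{gauss} and \eqref{holder} give
\begin{equation}\label{kdiff}
|k_1(t,s)-k_2(t,s)|\le\exp(-c\delta^{-2})\quad\text{for }t-s\ge2\delta .
\end{equation}

Let $\eta\le t\le T-\eta$. Call $N$ admissible at the time $t$ if $1\le N\le N_*$ and $\ell_{N-1}^{(1)}(t)\le L_1-\delta$. For such $N$, \eqref{ell}, \eqref{lower} and Cramer's rule give
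\[
\|M_N^{(1)}(t)^{-1}\|\le\exp(C\delta^{-7/4}).
\]
By \eqref{kdiff} and a Neumann series, the two inverse matrices differ by at most $\exp(-c\delta^{-2})$. So for admissible indices the quantities $\ell_N$ and $H_{N,N'}$ of the two rods differ by at most $\delta$.

For the largest admissible $N$, \eqref{ellL} gives
\[
L_2\ge\ell_N^{(2)}\ge\ell_N^{(1)}-\delta\ge L_1-2\delta .
\]
By symmetry, $|L_1-L_2|\le2\delta$.

For $0<x,y\le L-\delta$ the indices $N(x,t)$ and $N(y,s)$ of the first rod are admissible. Apply Lemma \ref{double} to both rods with these indices. In view of \eqref{ellx} we get
\[
|H_1-H_2|(x,t;y,s)\le C\delta^\gamma(t-s)^{-1/2}\le C\delta^{\gamma/2}
\]
if $\eta\le s$ and $s+4\delta^\gamma\le t\le T-\eta$. The continuity properties of $H$ extend the bound $C\delta^{\gamma/2}$ to all arguments. This proves \eqref{stabH}.

Now take $\tau=\delta^{\gamma/2}$. Then $|E_\tau^{(1)}-E_\tau^{(2)}|\le C\sqrt\tau$. Integrating \eqref{Etau} over $]0,L[\times]0,T-\tau[$ gives $\|E_\tau^{(i)}-\sqrt{a_i}\|_2^2\le C\tau^\beta$. The remaining strip has area at most $C\tau$. Hence $\|a_1-a_2\|_2\le C\tau^{\beta/2}$, which is \eqref{staba}.
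\end{proof}

\section{Lower order terms and a byproduct}

We return to the general equation \eqref{weak}, still with $k(t,s)=\Gamma(0,t;0,s)$. One may now change the space variable in a time-dependent way and multiply $u$ by a positive function. If this is done suitably at $x=0$, then $k$ does not change. We show that there is no other ambiguity.

\begin{theorem}\label{gauge}
Let two equations of the form \eqref{weak} satisfy \eqref{bounds}. Then $k_1=k_2$ if and only if
\begin{equation}\label{gaugeeq}
\Gamma_1(x,t;y,s)=\frac{p(x,t)}{p(y,s)}\,\Gamma_2(\Phi_t(x),t;\Phi_s(y),s)\,\Phi_s'(y),\qquad0<s<t<T,
\end{equation}
for some increasing $C^1$ diffeomorphisms $\Phi_t:[0,L_1]\to[0,L_2]$ and some $p>0$, such that $p$ and $\Phi_t'$ are continuous in $(x,t)$ and equal $1$ at $x=0$.
\end{theorem}

\begin{proof}
Setting $x=y=0$ in \eqref{gaugeeq} gives $k_1=k_2$. Conversely, let $k_1=k_2=k$. Put $w_i=\Gamma_i(\cdot\,;0,0)$ and $w_i^*=\Gamma_i(0,T;\cdot)$. These functions are positive and continuous for $0<t<T$, and $\int_0^{L_i}w_iw_i^*\,dx=k(T,0)$. So the equation
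\[
\int_0^x(w_1w_1^*)(z,t)\,dz=\int_0^{\Phi_t(x)}(w_2w_2^*)(z,t)\,dz
\]
defines a $C^1$ diffeomorphism $\Phi_t$. We write $\Phi(x,t)=(\Phi_t(x),t)$.

Fix $t_0$. Let $u_1,u_2$ be solutions of the two equations near $t_0$, with $f=0$, with any bounded fluxes at the far ends, and with the same values at $x=0$. Let $v_1,v_2$ be adjoint solutions near $t_0$ with the same values at $x=0$. Then $\mathbf v^TM_N^{-1}\mathbf u$ is the same for the two rods.

Given $x$, use \eqref{steps} to choose $N=N(\delta)$ with $x_N^{(1)}\to x$. Theorem \ref{basic} for $w_i,w_i^*$ shows that $x_N^{(2)}\to\Phi_{t_0}(x)$. The same theorem for $u_i,v_i$ then gives
\[
\int_0^x(u_1v_1)(z,t_0)\,dz=\int_0^{\Phi_{t_0}(x)}(u_2v_2)(z,t_0)\,dz .
\]
Differentiate in $x$. Taking first $v_i=w_i^*$ and then $u_i=w_i$, we find
\begin{equation}\label{ratios}
\frac{u_1}{w_1}=\frac{u_2}{w_2}\circ\Phi,\qquad\frac{v_1}{w_1^*}=\frac{v_2}{w_2^*}\circ\Phi .
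\end{equation}

Fix $Y=(y,s)$. The second identity, with $v_i=\Gamma_i(0,t;\cdot)$, says that the solutions
\[
u_1=\frac{\Gamma_1(\cdot\,;Y)}{w_1^*(Y)},\qquad u_2=\frac{\Gamma_2(\cdot\,;\Phi(Y))}{w_2^*(\Phi(Y))}
\]
have the same values at $x=0$ for $t>s$. So the first identity applies to them. It gives \eqref{gaugeeq} with $p=w_1/(w_2\circ\Phi)$, because $\Phi_t'=w_1w_1^*/((w_2w_2^*)\circ\Phi)$. At $x=0$ we have $w_1=w_2$ and $w_1^*=w_2^*$, and hence $p=\Phi_t'=1$.
\end{proof}

As a byproduct, the far end may exchange heat with its surroundings at an unknown rate. Replace the condition at $x=L$ in \eqref{heat} by $a\partial_xu+\rho(t)u=0$, with $\rho\in L^\infty(0,T)$. This is \eqref{weak} with $b_1=b_2=\rho x/L$, $q=\rho/L$ and $g=0$.

\begin{corollary}
For this boundary condition, $k$ determines $L$, and determines $a$ and $\rho$ almost everywhere.
\end{corollary}

\begin{proof}
Let two such rods have the same $k$. The constants $u_i=1$ are solutions with $f=0$ and $g=\rho_i$. So \eqref{ratios} gives $w_1=w_2\circ\Phi$. Reversing time exchanges $w_i$ and $w_i^*$ and preserves the definition of $\Phi$. Hence $w_1^*=w_2^*\circ\Phi$ as well. Therefore $p=1$ and $\Phi_t'=1$, so that $L_1=L_2$ and $\Gamma_1=\Gamma_2$.

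By Duhamel's formula, the two problems with zero initial value have the same solution for each source in $L^2(0,T;L^2)$. By density the same holds for sources in $L^2(0,T;(H^1)')$. Every smooth function that vanishes at $t=0$ is such a solution. Thus
\[
\int_0^L(a_1-a_2)u_x\varphi_x\,dx+(\rho_1-\rho_2)u(L)\varphi(L)=0\quad\text{for a.e.\ }t
\]
for all smooth $u(x)$ and $\varphi(x)$. The choice $u=\varphi=1$ gives $\rho_1=\rho_2$. The choice $u=x$ then gives $a_1=a_2$.
\end{proof}

\begin{remark}
The method is one-dimensional, since Proposition \ref{TN} uses the planarity of space-time. It says nothing about a bounded measurable time-dependent conductivity in two or more space dimensions. It would also be interesting to characterize the functions $k$ that come from a rod. For circular planar networks the answer is given by the signs of minors \cite{CIM}, and Proposition \ref{TN} supplies the corresponding necessary condition here.
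\end{remark}

\begin{thebibliography}{99}

\bibitem{A} D. G. Aronson, Non-negative solutions of linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.

\bibitem{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, Ann. of Math. 163 (2006), 265--299.

\bibitem{B} M. I. Belishev, Recent progress in the boundary control method, Inverse Problems 23 (2007), R1--R67.

\bibitem{BDK} L. Borcea, V. Druskin and L. Knizhnerman, On the continuum limit of a discrete inverse spectral problem on optimal finite difference grids, Comm. Pure Appl. Math. 58 (2005), 1231--1279.

\bibitem{C} A. Carasso, Determining surface temperatures from interior observations, SIAM J. Appl. Math. 42 (1982), 558--574.

\bibitem{CIM} E. B. Curtis, D. Ingerman and J. A. Morrow, Circular planar graphs and resistor networks, Linear Algebra Appl. 283 (1998), 115--150.

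\bibitem{DKN} Y. Daido, H. Kang and G. Nakamura, A probe method for the inverse boundary value problem of non-stationary heat equations, Inverse Problems 23 (2007), 1787--1800.

\bibitem{DL} R. Dautray and J.-L. Lions, Mathematical Analysis and Numerical Methods for Science and Technology, Vol. 5, Springer, 1992.

\bibitem{EI} A. Elayyan and V. Isakov, On uniqueness of recovery of the discontinuous conductivity coefficient of a parabolic equation, SIAM J. Math. Anal. 28 (1997), 49--59.

\bibitem{F} A. Feizmohammadi, An inverse boundary value problem for isotropic nonautonomous heat flows, arXiv:2203.13742.

\bibitem{FKU} A. Feizmohammadi, Y. Kian and G. Uhlmann, Partial data inverse problems for reaction-diffusion and heat equations, arXiv:2406.01387.

\bibitem{Fo} S. Fomin, Loop-erased walks and total positivity, Trans. Amer. Math. Soc. 353 (2001), 3563--3583.

\bibitem{G} P. Gaitan, H. Isozaki, O. Poisson, S. Siltanen and J. P. Tamminen, Inverse problems for time-dependent singular heat conductivities---one-dimensional case, SIAM J. Math. Anal. 45 (2013), 1675--1690.

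\bibitem{GK} F. R. Gantmacher and M. G. Krein, Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems, AMS Chelsea, 2002.

\bibitem{I} M. Ikehata, Two analytical formulae of the temperature inside a body by using partial lateral and initial data, arXiv:0810.1561.

\bibitem{KK} I. S. Kac and M. G. Krein, On the spectral functions of the string, Amer. Math. Soc. Transl. (2) 103 (1974), 19--102.

\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, Pacific J. Math. 9 (1959), 1141--1164.

\bibitem{N} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958), 931--954.

\bibitem{O} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, 2026, github.com/openai/math.

\bibitem{P} A. Postnikov, Total positivity, Grassmannians, and networks, arXiv:math/0609764.

\bibitem{SG} M. M. Sondhi and B. Gopinath, Determination of vocal-tract shape from impulse response at the lips, J. Acoust. Soc. Amer. 49 (1971), 1867--1873.

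\bibitem{T} R. Temam, Infinite-Dimensional Dynamical Systems in Mechanics and Physics, 2nd ed., Springer, 1997.

\end{thebibliography}

\end{document}
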